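\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjA}{Conjecture A}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fsl}{\mathfrak{sl}_2}
\newcommand{\ov}{\overline}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\NS}{NS}
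\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Perf}{Perf}

\begin{document}

\title[Holomorphic 2-forms and derived equivalences]{Holomorphic 2-forms on derived equivalent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that derived equivalent smooth complex projective varieties, of any dimension, have the same number of independent holomorphic $2$-forms. More precisely, the transcendental parts of their second cohomology groups are isomorphic rational Hodge structures. By restricting the equivalence along the pluricanonical system, we deduce that derived equivalent fivefolds with semiample canonical or anticanonical bundle, in particular Calabi--Yau fivefolds, have the same Hodge numbers. We also prove the invariance of all the numbers $h^{p,0}$ for arbitrary fivefolds, and for varieties with semiample canonical or anticanonical bundle whose Iitaka fibers have dimension at most five.
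\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hodge numbers and derived categories}

Let $X$ and $Y$ be smooth complex projective varieties with equivalent bounded derived categories of coherent sheaves, $\DD(X)\simeq\DD(Y)$. Then $X$ and $Y$ have the same dimension and the same Hochschild homology. The second fact means that for every $k$,
\begin{equation}\label{columns-eq}
\sum_{p-q=k}h^{p,q}(X)=\sum_{p-q=k}h^{p,q}(Y).
\end{equation}
An equivalence usually mixes the degrees in cohomology, so it does not identify the individual summands. They are nevertheless expected to be equal. This expectation is usually attributed to Kontsevich, and it would follow from Orlov's conjecture \cite{Or05} that $X$ and $Y$ have isomorphic rational motives.

\begin{conjA}
If $\DD(X)\simeq \DD(Y)$, then $h^{p,q}(X)=h^{p,q}(Y)$ for all $p$ and $q$.
\end{conjA}

Popa and Schnell \cite{PS} proved the invariance of $h^{1,0}$ in all dimensions and deduced Conjecture A for threefolds. Abuaf \cite{Ab} conjectured that the algebra $H^*(X,\OO_X)$ is a derived invariant, and proved this in dimension at most four. The numbers $h^{p,0}$ are also invariant for varieties of maximal Albanese dimension \cite{CP}. Conjecture A holds for varieties of general type, since these are K-equivalent when they are derived equivalent \cite{Ka}, and for hyperk\"ahler varieties \cite{Ta}. It fails in positive characteristic \cite{AB}. To our knowledge, the invariance of $h^{2,0}$ has been open in every dimension $\ge 5$.

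\subsection{Invariance of $h^{2,0}$ and applications}

Set $T(X)=H^2(X,\Q)/\NS(X)_\Q$. This is a rational Hodge structure of dimension $b_2(X)-\rho(X)$, where $\rho$ is the Picard number. Our main result is the analog of the theorem of Popa and Schnell in degree two.

\begin{theorem}\label{main-thm}
Let $X$ and $Y$ be smooth complex projective varieties with $\DD(X)\simeq\DD(Y)$. Then there is an isomorphism of rational Hodge structures $T(X)\simeq T(Y)$, induced by an algebraic cycle on $X\times Y$. In particular,
$$h^{2,0}(X)=h^{2,0}(Y).$$
\end{theorem}

The proof rests on the following observation. The cup product with a class in $H^2(X,\OO_X)$ is an operator on $H^*(X,\C)$ with two properties: it comes from the action of Hochschild cohomology, and it commutes with its complex conjugate. Both properties survive a derived equivalence. Using the Hodge--Riemann relations on $Y$, we show that a nonzero operator with these two properties cannot annihilate the class $\exp(i\eta)$, where $\eta$ is an ample class on $Y$. Evaluation on this class then embeds $H^2(X,\OO_X)$ into $H^2(Y,\OO_Y)$.

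Two earlier arguments are close to this one. Abuaf \cite{Ab} compares the algebras $H^*(\OO)$ by letting Hochschild cohomology act on line bundles. For this he needs a line bundle whose image has nonzero rank, which is where his bound on the dimension enters. Taelman \cite{Ta} uses the action of $HH^2$ together with the complex conjugate action, in the holomorphic symplectic case. The new ingredient here is Proposition \ref{key-prop}, which holds on every smooth projective variety.

For the applications we combine Theorem \ref{main-thm} with a computation of signatures, and with the restriction of the equivalence to the complement of a pluricanonical divisor or to the generic fiber of the pluricanonical map.

\begin{theorem}\label{fivefold-thm}
Let $X$ and $Y$ be derived equivalent smooth complex projective fivefolds.

\noindent
(i) We have $h^{p,q}(X)=h^{p,q}(Y)$ for all $p\neq q$, and
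$$h^{1,1}(X)-h^{1,1}(Y)=h^{2,2}(Y)-h^{2,2}(X)=\rho(X)-\rho(Y)=\frac{c_1c_4(X)-c_1c_4(Y)}{24}.$$

\noindent
(ii) If $\omega_X$ or $\omega_X^{-1}$ is semiample, then Conjecture A holds for $X$ and $Y$.
\end{theorem}

\begin{theorem}\label{fibration-thm}
Let $X$ and $Y$ be derived equivalent smooth complex projective varieties of dimension $n$. Assume that $\omega_X$ or $\omega_X^{-1}$ is semiample, of Iitaka dimension at least $n-5$. Then $h^{p,0}(X)=h^{p,0}(Y)$ for all $p$.
\end{theorem}

We do not prove Conjecture A in general. In particular, the method does not extend directly to $3$-forms, because the analog of Proposition \ref{key-prop} in degree three is false (see Example \ref{three-ex}).

\subsection{Outline of paper}

In Section \ref{prelim-sec} we collect the facts we need about Fourier--Mukai functors and the Hodge metric. In Section \ref{main-sec} we prove Proposition \ref{key-prop} and Theorem \ref{main-thm}. Section \ref{appl-sec} contains the applications: Theorem \ref{fivefold-thm} is proved in Section \ref{fivefold-sec}, and Theorem \ref{fibration-thm} in Section \ref{fibration-sec}.

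\subsection{Conventions}

Unless stated otherwise, varieties are smooth, connected and projective over $\C$, and equivalences are exact and $\C$-linear. The letter $i$ always denotes $\sqrt{-1}$. We write
$$H(X)=H^*(X,\C),\qquad H_k(X)=\bigoplus_{p-q=k}H^{p,q}(X),$$
and we identify $H^{p,q}(X)$ with $H^q(X,\Omega^p_X)$. The cup product with a class $b$ is denoted by $\mu_b$. The complex conjugate of $x\in\End H(X)$ is the linear operator $\ov{x}$ given by $\ov{x}(v)=\ov{x(\ov{v})}$. The topological Euler characteristic is denoted by $\chi$.

\section{Fourier--Mukai functors and the Hodge metric}\label{prelim-sec}

The material of this section is standard.

\subsection{The action of an equivalence on cohomology}\label{FM-sec}

Let $\Phi:\DD(X)\to\DD(Y)$ be an equivalence. By Orlov's theorem \cite{Or03}, which holds for smooth projective varieties over any field, $\Phi$ is the Fourier--Mukai functor with some kernel $\KK\in\DD(X\times Y)$. The inverse functor has a kernel with the same support. Since $\Phi$ commutes with Serre functors,
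\begin{equation}\label{serre-eq}
\KK\otimes\pi_X^*\omega_X\simeq\KK\otimes\pi_Y^*\omega_Y,
\end{equation}
where $\pi_X$ and $\pi_Y$ are the projections. The algebraic class $\operatorname{ch}(\KK)\sqrt{\operatorname{td}(X\times Y)}$ defines an isomorphism
$$\Psi:H(X)\to H(Y)$$
with the following properties (see \cite[Ch.~5]{Hu06}).

\begin{itemize}
\item[(F1)] $\Psi$ is defined over $\Q$ and maps $H_k(X)$ to $H_k(Y)$. Its inverse is also given by an algebraic class.
\item[(F2)] $\Psi$ preserves the Mukai pairing $\int e^{c_1/2}\,v^\vee v'$, where $v^\vee=i^mv$ for $v$ of degree $m$.
\item[(F3)] $\Psi\circ\mu_{c_1(X)}=\mu_{c_1(Y)}\circ\Psi$.
\end{itemize}

For (F3), note that by \eqref{serre-eq} the map $\Psi$ intertwines the unipotent operators of multiplication by $e^{-c_1}$, and take logarithms.

\subsection{Polyvector fields}

The space
$$HT^r(X)=\bigoplus_{j}H^{r-j}(X,{\textstyle\bigwedge^j}T_X)$$
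acts on $H(X)$ by contraction, and its $j$th summand maps $H^{p,q}$ to $H^{p-j,\,q+r-j}$. Let
$$\fa^r(X)\subset\End H(X)$$
be the space of operators obtained in this way. These operators map $H_k(X)$ to $H_{k-r}(X)$. The summand $H^r(X,\OO_X)=H^{0,r}(X)$ acts by cup products.

After a twist by the square root of the Todd class, the Hochschild--Kostant--Rosenberg isomorphisms identify this action with the action of $HH^r(X)$ on $HH_*(X)$. This is C\u{a}ld\u{a}raru's conjecture, proved in \cite{CRV}. Under the same identification, $\Psi$ becomes the map induced by $\Phi$ on Hochschild homology \cite[Theorem 1.2]{MS}. As in \cite{Ta}, we conclude:

\begin{itemize}
\item[(F4)] $\Psi\,\fa^r(X)\,\Psi^{-1}=\fa^r(Y)$ for every $r$.
\end{itemize}

\subsection{The Hodge metric}\label{metric-sec}

Let $Y$ have dimension $n$. Fix an ample class $\eta\in H^2(Y,\Q)$ and a K\"ahler form representing it. Harmonic representatives give a positive definite Hermitian form $\lan u,v\ran=\int u\wedge *\ov{v}$ on $H(Y)$. We write $x^*$ for the adjoint of an operator $x$, and we set $\|x\|^2=\tr(xx^*)$.

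Let $L=\mu_\eta$ and $\Lambda=L^*$, and let $h$ act on $H^m(Y,\C)$ by $m-n$. These three operators are real, preserve each $H_k(Y)$, and satisfy
$$[h,L]=2L,\qquad [h,\Lambda]=-2\Lambda,\qquad [L,\Lambda]=h.$$
Thus $SL_2(\C)$ acts on $H(Y)$, and by conjugation on $\End H(Y)$. By the \emph{weight} of an operator we mean its eigenvalue for $\ad h$. Set
$$w=\exp\bigl(\tfrac{\pi}{2}(L-\Lambda)\bigr),$$
and let $C$ be the Weil operator, acting on $H_k(Y)$ by $i^k$. The operators $w$ and $C$ are real and commute with each other.

Following Looijenga and Lunts \cite{LL}, up to a sign convention, we consider the nondegenerate bilinear form
$$\phi(u,v)=(-1)^{m(m+1)/2}\int_Y uv\qquad\text{for } u\in H^m(Y,\C).$$
We call an operator $x$ \emph{skew} if $\phi(xu,v)+\phi(u,xv)=0$ for all $u$ and $v$. The skew operators form a Lie algebra.

\begin{lemma}\label{skew-lem}
(i) The following operators are skew: $h$, $L$, $\Lambda$, the operators $\mu_b$ with $b\in H^2(Y,\C)$, and the contractions with classes in $H^1(Y,T_Y)$.

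\noindent
(ii) If $x$ is skew and maps each $H_k(Y)$ to $H_{k-2}(Y)$, then $\ov{x}=wx^*w^{-1}$.
\end{lemma}

\begin{proof}
(i) The claim is clear for $h$. For $\mu_b$, and in particular for $L$, it holds because $m(m+1)/2$ changes parity when $m$ increases by $2$. The contraction with a class in $H^1(Y,T_Y)$ is a derivation of $H(Y)$ of degree zero that vanishes on $H^{2n}(Y,\C)$, so it is skew. Finally, let $x^\dagger$ be defined by $\phi(xu,v)=\phi(u,x^\dagger v)$. The Lie algebra automorphism $x\mapsto -x^\dagger$ fixes $L$ and $h$. It therefore fixes $\Lambda$, which is the unique operator completing them to an $\fsl$-triple.

(ii) For a primitive class $u$ of degree $l$ and $0\le j\le n-l$ we have
$$*\frac{L^ju}{j!}=(-1)^{l(l+1)/2}\frac{L^{n-l-j}Cu}{(n-l-j)!},\qquad
w\frac{L^ju}{j!}=(-1)^j\frac{L^{n-l-j}u}{(n-l-j)!}.$$
The first equality is Weil's formula \cite[Proposition 1.2.31]{Hu05}, and the second holds in any irreducible representation of $SL_2$. Hence $*=(-1)^{m(m+1)/2}wC$ on $H^m(Y,\C)$, that is, $\lan u,v\ran=\phi(u,wC\ov{v})$. The operator $w^{-1}xw$ anticommutes with $C$, so
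$$\lan xu,v\ran=-\phi(u,xwC\ov{v})=\phi\bigl(u,wC(w^{-1}xw)\ov{v}\bigr)=\lan u,w^{-1}\ov{x}wv\ran.$$
Thus $x^*=w^{-1}\ov{x}w$.
\end{proof}

\section{Operators commuting with their conjugates and proof of Theorem \ref{main-thm}}\label{main-sec}

\subsection{The action of $\fsl$ on contractions}

We keep the notation of Section \ref{metric-sec} and write $\fa^r=\fa^r(Y)$.

\begin{lemma}\label{borel-lem}
(i) The space $\fa^r$ is stable under $\ad h$ and $\ad L$. Its weights belong to $\{r,r-2,\ldots,-r\}$, and its elements of weight $r$ are the operators $\mu_\beta$ with $\beta\in H^{0,r}(Y)$.

\noindent
(ii) For $a\in\fa^r$ and $t\in\C$ there is a class $\lambda_t(a)\in H^{0,r}(Y)$, linear in $a$ and polynomial in $t$, such that
$$a(e^{t\eta})=\lambda_t(a)\,e^{t\eta}.$$
\end{lemma}

\begin{proof}
(i) The summand $H^{r-j}(Y,\bigwedge^jT_Y)$ acts with weight $r-2j$, so we only have to check the stability under $\ad L$. We do this on Dolbeault complexes, denoting the K\"ahler form also by $\eta$. For a local vector field $\xi$ of type $(1,0)$, the commutator of $\iota_\xi$ with the multiplication by $\eta$ is the multiplication by the $(0,1)$-form $\iota_\xi\eta$. The latter anticommutes with the contraction by any vector field of type $(1,0)$. It follows that the commutator of $L$ with the action of a class in $H^{r-j}(Y,\bigwedge^jT_Y)$ is, up to sign, the action of the class in $H^{r-j+1}(Y,\bigwedge^{j-1}T_Y)$ obtained by contracting it with $\eta$.

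(ii) By (i), the operator $e^{-tL}ae^{tL}=e^{-t\ad L}(a)$ belongs to $\fa^r$. Take for $\lambda_t(a)$ its value on $1$.
\end{proof}

\begin{lemma}\label{hull-lem}
Let $\fb\subset\End H(Y)$ be the $\fsl$-submodule generated by $\fa^2$. The weights of $\fb$ belong to $\{2,0,-2\}$, and its elements of weight $2$ are the operators $\mu_\beta$ with $\beta\in H^{0,2}(Y)$. Furthermore, $\ov{x}=wx^*w^{-1}$ for every $x\in\fb$.
\end{lemma}

\begin{proof}
By Lemma \ref{borel-lem}(i) and the Poincar\'e--Birkhoff--Witt theorem, $\fb=\sum_{j\ge0}(\ad\Lambda)^j\fa^2$. So the weights of $\fb$ are even and at most $2$, and $\fb$ has the same elements of weight $2$ as $\fa^2$. The weights of a finite dimensional $\fsl$-module are symmetric about zero, which gives the first assertion.

It follows that $(\ad\Lambda)^2$ maps the part of weight $2$ of $\fb$ onto the part of weight $-2$. Thus $\fb$ is generated by the operators coming from $H^2(Y,\OO_Y)$ and $H^1(Y,T_Y)$, and so it consists of skew operators by Lemma \ref{skew-lem}(i). All elements of $\fb$ map $H_k(Y)$ to $H_{k-2}(Y)$, so Lemma \ref{skew-lem}(ii) applies.
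\end{proof}

\subsection{A nonvanishing statement}

\begin{proposition}\label{key-prop}
Let $r=1$ or $2$, and let $a\in\fa^r$ satisfy $a\ov{a}=(-1)^r\ov{a}a$. If $a(e^{i\eta})=0$, then $a=0$.
\end{proposition}

\begin{proof}
{\bf Case $r=2$}. Consider the self-adjoint operator
$$\Gamma=i(L-\Lambda).$$
(The grading that it defines is familiar from generalized K\"ahler geometry, see \cite{Gu}.) In the standard representation of $\fsl$ this element has eigenvalues $\pm1$, so we can choose $g\in SL_2(\C)$ with $g\Gamma g^{-1}=-h$. By Lemma \ref{hull-lem}, we can write
$$a=a_++a_0+a_-,\qquad [\Gamma,a_\pm]=\pm2a_\pm,\qquad [\Gamma,a_0]=0,$$
where all three terms belong to $\fb$.

First, we show that $a_-=0$. Since $\Lambda(\eta^j/j!)=(n-j+1)\,\eta^{j-1}/(j-1)!$, the coefficient of $\eta^j/j!$ in $\Gamma(e^{i\eta})$ is
$$i\bigl(i^{j-1}j-i^{j+1}(n-j)\bigr)=n\,i^j.$$
Thus $\Gamma(e^{i\eta})=ne^{i\eta}$. The classes $a_+(e^{i\eta})$, $a_0(e^{i\eta})$ and $a_-(e^{i\eta})$ lie in different eigenspaces of $\Gamma$ and their sum is zero, so $a_-(e^{i\eta})=0$. Now $g(e^{i\eta})$ is an eigenvector of $h$ with the eigenvalue $-n$, hence it is a nonzero multiple of $1$. The operator $ga_-g^{-1}\in\fb$ has weight $2$, hence it equals $\mu_\beta$ for some $\beta$. It annihilates $1$, so $\beta=0$ and $a_-=0$.

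Next, we use the conjugate operator. We have $w=\exp(-i\pi\Gamma/2)$, while $[\Gamma,a_0^*]=0$ and $[\Gamma,a_+^*]=-2a_+^*$. So Lemma \ref{hull-lem} gives
$$\ov{a}=w(a_0^*+a_+^*)w^{-1}=a_0^*-a_+^*.$$
The operators $a_+a_0^*$ and $a_0a_+^*$ have trace zero, because they shift the eigenvalues of $\Gamma$. Since $a$ and $\ov{a}$ commute, we get
$$0=\tr\bigl(\Gamma[a,\ov{a}]\bigr)=\tr\bigl([\Gamma,a]\,\ov{a}\bigr)=-2\|a_+\|^2,$$
so $a_+=0$. Finally, $a$ is nilpotent, since it maps $H_k(Y)$ to $H_{k-2}(Y)$. As it commutes with $\ov{a}$, the product $a\ov{a}$ is also nilpotent. Therefore $0=\tr(a\ov{a})=\|a_0\|^2$, and $a=0$.

\smallskip

\noindent
{\bf Case $r=1$}. Write $a=\mu_\beta+\iota_\xi$, where $\beta\in H^{0,1}(Y)$ and $\xi\in H^0(Y,T_Y)$. The condition $a(e^{i\eta})=0$ says that $\iota_\xi\eta=i\beta$. Let $c\in\C$ be the contraction of $\xi$ with the holomorphic $1$-form $\ov{\beta}$. Then
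$$0=(a\ov{a}+\ov{a}a)(1)=c+\ov{c}.$$
On the other hand, applying the derivation $\iota_\xi$ to the equality $\ov{\beta}\eta^n=0$ and integrating, we obtain
$$c\int_Y\eta^n=n\int_Y i\,\ov{\beta}\,\beta\,\eta^{n-1}.$$
The right-hand side is positive unless $\beta=0$. Hence $\beta=0$ and $\iota_\xi\eta=0$. Thus $a=\iota_\xi$ has weight $-1$ and is annihilated by $\ad L$. In a finite dimensional $\fsl$-module this forces $a=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main-thm}}

Let $\Phi$ and $\Psi$ be as in Section \ref{FM-sec}, and let $\eta$ be an ample class on $Y$. For $t\in\C$ we define a linear map
\begin{equation}\label{Ft-eq}
F_t:H^r(X,\C)\to H^r(Y,\C):\ b\mapsto\Bigl[e^{-t\eta}\cdot\Psi\bigl(b\cdot\Psi^{-1}(e^{t\eta})\bigr)\Bigr]_r,
\end{equation}
where $[\ \cdot\ ]_r$ denotes the component of degree $r$. It depends polynomially on $t$.

\begin{proposition}\label{Ft-prop}
For $t\in\Q$ the map $F_t$ is a morphism of rational Hodge structures, induced by an algebraic cycle. If $r=1$ or $2$, then $F_t$ is injective on $H^{0,r}(X)$ for all but finitely many $t$.
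\end{proposition}

\begin{proof}
For $t\in\Q$ the classes $e^{\pm t\eta}$ and $\Psi^{-1}(e^{t\eta})$ are algebraic. So the expression in brackets in \eqref{Ft-eq} is given by an algebraic correspondence with rational coefficients. The map $F_t$ is given by the component of codimension $n$ of this correspondence, which proves the first assertion.

Let $\alpha\in H^{0,r}(X)$, and set $a=\Psi\mu_\alpha\Psi^{-1}$. By (F4) we have $a\in\fa^r(Y)$, and by definition $F_t(\alpha)=\lambda_t(a)$. Since $\Psi$ is real, $\ov{a}=\Psi\mu_{\ov{\alpha}}\Psi^{-1}$. The cup product on $X$ is graded commutative, so $a\ov{a}=(-1)^r\ov{a}a$. Now suppose that $F_i(\alpha)=0$. Then $a(e^{i\eta})=0$, so $a=0$ by Proposition \ref{key-prop}, and hence $\alpha=0$.

Thus $F_t$ is injective on $H^{0,r}(X)$ for $t=i$. Injectivity means that some maximal minor is nonzero, and these minors are polynomials in $t$.
\end{proof}

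\begin{proof}[Proof of Theorem \ref{main-thm}]
Take $r=2$, and choose $t\in\Q$ such that $F_t$ is injective on $H^{0,2}(X)$. The map $F_t$ sends $\NS(X)_\Q$ to $\NS(Y)_\Q$, so it induces a morphism of Hodge structures $T(X)\to T(Y)$. The kernel of this morphism has no component of type $(0,2)$, so it is of pure type $(1,1)$. But $T(X)$ contains no nonzero Hodge classes, by the Lefschetz theorem on $(1,1)$-classes and the semisimplicity of polarizable Hodge structures. Therefore $T(X)\to T(Y)$ is injective. Applying the same argument to $\Phi^{-1}$ we get $\dim T(Y)\le\dim T(X)$, so it is an isomorphism.
\end{proof}

For $r=1$ the same argument gives an isomorphism of Hodge structures $H^1(X,\Q)\simeq H^1(Y,\Q)$, which recovers the corresponding result of \cite{PS}.

\subsection{Some consequences, and an example in degree three}

\begin{corollary}
Assume that $\DD(X)\simeq\DD(Y)$.

\noindent
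(i) The maximal divisible subgroups of $\Br(X)$ and $\Br(Y)$ are isomorphic. In particular, $\Br(X)$ is finite if and only if $\Br(Y)$ is finite.

\noindent
(ii) The graded algebras generated under the wedge product by the holomorphic $2$-forms on $X$ and on $Y$ are isomorphic. In particular, the maximal rank of a holomorphic $2$-form is the same on $X$ and on $Y$.
\end{corollary}

\begin{proof}
(i) By the exponential sequence, $\Br(X)$ is the direct sum of $(\Q/\Z)^{b_2-\rho}$ and a finite group.

(ii) By complex conjugation, it is enough to compare the subalgebras $R(X)\subset H(X)$ and $R(Y)\subset H(Y)$ generated by $H^{0,2}$. Choose $t$ such that $F_t:H^{0,2}(X)\to H^{0,2}(Y)$ is bijective. Let $\alpha_1,\ldots,\alpha_s$ be a basis of $H^{0,2}(X)$, and set $a_j=\Psi\mu_{\alpha_j}\Psi^{-1}$. The operators in $\fa^2(Y)$ commute with the cup products by classes in $H^{0,2}(Y)$. So for every polynomial $P$, Lemma \ref{borel-lem}(ii) gives
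$$P(a_1,\ldots,a_s)(e^{t\eta})=P(F_t\alpha_1,\ldots,F_t\alpha_s)\,e^{t\eta}.$$
Hence every relation among the $\alpha_j$ also holds among the $F_t\alpha_j$, and $F_t$ extends to a surjective homomorphism $R(X)\to R(Y)$. By symmetry the two algebras have the same dimension.
\end{proof}

The whole Brauer group is not a derived invariant, see \cite{Ad}.

\begin{example}\label{three-ex}
Proposition \ref{key-prop} fails for $r=3$. Let $Y$ be a Calabi--Yau threefold with $h^{1,0}=h^{2,0}=0$ and $\rho\ge2$, and let $\sigma$ be a holomorphic volume form. Choose a nonzero real class $u\in H^{2,2}(Y)$ with $u\eta=0$. Let $a\in\fa^3$ be the contraction with the class in $H^2(Y,T_Y)$ for which $a(\sigma)=u$. This is an odd derivation, and it vanishes on all Hodge components except $H^{3,0}$ and $H^{1,1}$. For $v\in H^{1,1}(Y)$ put $c(v)=\int uv\big/\!\int\sigma\ov{\sigma}$. Applying $a$ to the equality $\sigma v=0$, we get $a(v)=c(v)\ov{\sigma}$. Since $\int\sigma\ov{\sigma}$ is purely imaginary, $\ov{a}(v)=-c(v)\sigma$, while $\ov{a}(\ov{\sigma})=u$. It follows that $a\ov{a}+\ov{a}a=0$ and $a(e^{i\eta})=0$, although $a\ne0$.
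\end{example}

\section{Applications to other Hodge numbers}\label{appl-sec}

\subsection{Signatures}

For a variety $X$ of dimension $n$, consider the sesquilinear form
$$\psi(v,v')=\int_X v^\vee\,\ov{v'}$$
on $H(X)$. It is the Mukai pairing of $v$ with $e^{-c_1/2}\,\ov{v'}$, so by (F1)--(F3) it is preserved by $\Psi$. The following lemma is a form of the Hodge index theorem. We claim no novelty for it, or for the resulting invariance of signatures.

\begin{lemma}\label{sign-lem}
Let $p_0+q_0=n$ and $k=p_0-q_0$. Let $W\subset H(X)$ be a subspace which is the sum of its Hodge components $W^{p,q}$, and which is stable under the operators $L$ and $\Lambda$ of some ample class. Then $\psi$ is a nondegenerate Hermitian form on $W\cap H_k(X)$, and its signature is
$$\epsilon\cdot\sum_{j\in\Z}(-1)^j\dim W^{p_0+j,\,q_0+j},$$
where the sign $\epsilon=\pm1$ depends only on $n$ and $k$.
\end{lemma}

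\begin{proof}
The form $\psi$ is Hermitian on the classes whose degree has the parity of $n$. For each $j\ge0$ choose a basis of the primitive part of $W^{p_0-j,\,q_0-j}$, orthogonal for the Hodge--Riemann form. The strings $u,Lu,\ldots,L^{2j}u$ generated by these basis vectors form a basis of $W\cap H_k(X)$, and different strings are $\psi$-orthogonal.

The span of such a string is the orthogonal sum of $j$ hyperbolic planes and of the line spanned by $L^ju$. By the Hodge--Riemann relations, the sign of $\psi(L^ju,L^ju)$ is $i^{n-k}(-1)^{m(m-1)/2}$, where $m=n-2j$. This equals $(-1)^j\epsilon$ for $\epsilon=i^{n-k}(-1)^{n(n-1)/2}$. The same string contributes $(-1)^j$ to the alternating sum.
\end{proof}

\subsection{Restricting to the complement of a pluricanonical divisor}\label{divisor-sec}

We recall how $\Phi$ acts on pluricanonical sections (see \cite{Or03}, \cite{To} and \cite[Ch.~6]{Hu06}). Convolution with $\KK$ gives equivalences $\DD(X\times X)\simeq\DD(X\times Y)\simeq\DD(Y\times Y)$. Together with \eqref{serre-eq}, they give isomorphisms
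$$H^0(X,\omega_X^m)\to H^0(Y,\omega_Y^m):\ s\mapsto s',\qquad m\in\Z,$$
compatible with products. The section $s'$ is characterized by the condition that $\pi_X^*s$ and $\pi_Y^*s'$ define the same morphism
\begin{equation}\label{section-eq}
\KK\to\KK\otimes\pi_X^*\omega_X^m\simeq\KK\otimes\pi_Y^*\omega_Y^m.
\end{equation}

Let $(x,y)$ be a point in the support of $\KK$. By Nakayama's lemma, \eqref{section-eq} is an isomorphism near $(x,y)$ if and only if $s(x)\ne0$, and likewise for $s'$. Hence
\begin{equation}\label{support-eq}
s(x)=0\iff s'(y)=0.
\end{equation}
The support of $\KK$ surjects onto $X$ and $Y$. So $\omega_X^m$ is globally generated if and only if $\omega_Y^m$ is.

\begin{proposition}\label{chern-prop}
Assume that $\DD(X)\simeq\DD(Y)$, and that $\omega_X$ or $\omega_X^{-1}$ is semiample. Then $c_1^jc_{n-j}(X)=c_1^jc_{n-j}(Y)$ for all $j$.
\end{proposition}

\begin{proof}
For $j=0$ this is the equality $\chi(X)=\chi(Y)$, which follows from \eqref{columns-eq}.

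Take $m\neq 0$ such that $\omega_X^m$ is globally generated, and let $s$ be a general section of $\omega_X^m$. The zero loci $E\subset X$ and $E'\subset Y$ of $s$ and $s'$ are smooth, possibly empty, divisors. Let $U$ and $U'$ be their complements. By \eqref{support-eq}, the support of $\KK$ has the same intersection with $U\times Y$ as with $X\times U'$, and the same is true for the inverse kernel. Therefore the restrictions of the two kernels to $U\times U'$ have supports proper over both factors, and their convolutions are the restrictions of the structure sheaves of the diagonals. So they define an equivalence of dg-categories $\Perf(U)\simeq\Perf(U')$.

The periodic cyclic homology groups of $\Perf(U)$ are the even and the odd parts of $H^*(U,\C)$, see \cite{Ke} and \cite{We}. Hence $\chi(U)=\chi(U')$, and so $\chi(E)=\chi(E')$. By adjunction,
$$\chi(E)=\int_X\frac{-mc_1}{1-mc_1}\,c(T_X)=-\sum_{j=1}^n m^j\,c_1^jc_{n-j}(X),$$
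and similarly for $E'$. These two polynomials in $m$ agree for infinitely many $m$, so they have the same coefficients.
\end{proof}

\subsection{Fivefolds}\label{fivefold-sec}

\begin{proof}[Proof of Theorem \ref{fivefold-thm}]
(i) Using the symmetries of the Hodge diamond, we obtain from \eqref{columns-eq}, for $k=5,4,\ldots,0$, that the following numbers are the same for $X$ and $Y$:
\begin{gather*}
h^{5,0},\qquad h^{4,0},\qquad 2h^{3,0}+h^{4,1},\qquad h^{2,0}+h^{3,1},\\
2h^{1,0}+2h^{2,1}+h^{3,2},\qquad h^{1,1}+h^{2,2}.
\end{gather*}
Lemma \ref{sign-lem}, applied to the whole cohomology with $k=3$ and $k=1$, shows the same for
$$h^{4,1}-2h^{3,0},\qquad h^{3,2}-2h^{2,1}+2h^{1,0}.$$
The number $h^{1,0}$ is invariant by \cite{PS}, and $h^{2,0}$ is invariant by Theorem \ref{main-thm}. Together these determine all $h^{p,q}$ with $p\ne q$.

Set $\delta=h^{1,1}(X)-h^{1,1}(Y)=h^{2,2}(Y)-h^{2,2}(X)$. Since $h^{1,1}=\rho+\dim T-2h^{2,0}$, Theorem \ref{main-thm} gives $\delta=\rho(X)-\rho(Y)$. Now we use the identity of Libgober and Wood \cite{LW}, which in dimension $n$ can be written as
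$$\sum_{p,q}(-1)^{p+q}\Bigl(p-\frac n2\Bigr)^2h^{p,q}=\frac{n}{12}\,c_n+\frac16\,c_1c_{n-1}.$$
The left-hand sides for $X$ and $Y$ differ by $2\cdot\frac94\,\delta-2\cdot\frac14\,\delta=4\delta$, and $c_5(X)=c_5(Y)$. Hence $24\delta=c_1c_4(X)-c_1c_4(Y)$.

(ii) In this case $\delta=0$ by Proposition \ref{chern-prop}.
\end{proof}

\subsection{Fibrations with fibers of dimension at most five}\label{fibration-sec}

The maps $F_t$ are given by an explicit formula, so they can be used in families.

\begin{proposition}\label{family-prop}
Let $f:X\to B$ and $f':Y\to B$ be surjective morphisms with connected fibers onto a normal projective variety $B$. Assume that their generic fibers have dimension $d\le5$ and are derived equivalent over the field $\C(B)$. Then $h^{p,0}(X)=h^{p,0}(Y)$ for all $p$.
\end{proposition}

\begin{proof}
By Orlov's theorem, the equivalence of the generic fibers and its inverse are given by kernels. We spread out these kernels, and the isomorphisms of their convolutions with the diagonals, over a smooth dense open subset $S\subset B$ over which $f$ and $f'$ are smooth. By base change we get an equivalence $\DD(X_b)\simeq\DD(Y_b)$ for every $b\in S$. Let $\V^m_X$ and $\V_Y^m$ be the variations of Hodge structure $R^mf_*\Q$ and $R^mf'_*\Q$ on $S$. The isomorphisms $\Psi_b$ are given by the restrictions of a single cohomology class on the fibered product, so they form an isomorphism of local systems
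$$\Psi:\bigoplus_m\V^m_X\to\bigoplus_m\V^m_Y.$$
By (F1), its components are morphisms of variations of Hodge structure, up to Tate twists.

The category of polarizable rational variations of Hodge structure on $S$ is semisimple \cite{De71}. Let us call a simple variation $\M$ of weight $r$ \emph{normalized} if all its Hodge types $(p,q)$ have $p,q\ge0$ and the type $(r,0)$ occurs. Every simple summand of $\V^m_X$ has the form $\M(-j)$, where $\M$ is normalized of weight $r=m-2j$ and $0\le j\le d-r$.

Fix a normalized $\M$ of weight $r\le d$, and let $n_j(X)$ be the multiplicity of $\M(-j)$ in $\V_X^{r+2j}$. We claim that
\begin{equation}\label{mult-eq}
n_0(X)=n_0(Y).
\end{equation}

\noindent
{\bf Case $r=0$}. This is clear, since $\V^0_X=\V_Y^0=\Q$.

\noindent
{\bf Case $r=1$ or $2$}. Take an ample class $\eta$ on $Y$ and a point $b\in S$. For $t\in\Q$, formula \eqref{Ft-eq} applied to the fibers defines a morphism of variations $F_t:\V_X^r\to\V_Y^r$. By Proposition \ref{Ft-prop}, we can choose $t$ so that it is injective on $H^{0,r}(X_b)$. Then its kernel contains no copy of $\M$, so $n_0(X)\le n_0(Y)$. The opposite inequality follows by symmetry.

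\noindent
{\bf Case $r\ge3$}. Here $d-r\le2$. Let $W_X\subset H(X_b)$ be the complexified fiber at $b$ of the sum of all the subvariations isomorphic to Tate twists of $\M$, and define $W_Y$ in the same way. Then $\Psi_b(W_X)=W_Y$, so $\sum_jn_j(X)=\sum_jn_j(Y)$. By the hard Lefschetz theorem $n_j=n_{d-r-j}$, which proves \eqref{mult-eq} if $d-r\le1$. If $d-r=2$, we obtain the invariance of $2n_0+n_1$. The operators $L$ and $\Lambda$ of an ample class are morphisms of variations up to twists, so they preserve $W_X$. By Lemma \ref{sign-lem}, the signature of $\psi$ on $W_X\cap H_r(X_b)$ is
$$\epsilon\cdot\dim\M_b^{r,0}\cdot\bigl(n_1(X)-2n_0(X)\bigr).$$
The same holds for $Y$. Hence $n_1-2n_0$ is also invariant, and \eqref{mult-eq} follows.

\smallskip

It remains to express $h^{p,0}(X)$ in terms of the multiplicities $n_0$. Set $X_S=f^{-1}(S)$. The part of weight $p$ of $H^p(X_S,\Q)$ is the quotient of $H^p(X,\Q)$ by the images of the Gysin maps from resolutions of the components of $X\setminus X_S$ (see \cite{De71}, \cite{De74}). These images have no component of type $(p,0)$. Thus $h^{p,0}(X)$ is the Hodge number of type $(p,0)$ of the mixed Hodge structure $H^p(X_S,\Q)$. By the decomposition theorem for Hodge modules \cite{Sa}, there is an isomorphism of mixed Hodge structures
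$$H^p(X_S,\Q)\simeq\bigoplus_m H^{p-m}(S,\V^m_X).$$
For normalized $\M$, the Hodge types of $H^*(S,\M)$ have nonnegative entries. So the summands $\M(-j)$ with $j>0$ do not contribute to the type $(p,0)$. The remaining summands are the same for $X$ and $Y$, by \eqref{mult-eq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibration-thm}]
By Section \ref{divisor-sec}, the corresponding bundle $\omega_Y^{\pm1}$ is also semiample, and the map $s\mapsto s'$ identifies the section rings of $\omega_X^{\pm1}$ and $\omega_Y^{\pm1}$. Let $B$ be the $\operatorname{Proj}$ of this ring. It is a normal projective variety of dimension at least $n-5$, and we have surjective morphisms with connected fibers $f:X\to B$ and $f':Y\to B$. By Proposition \ref{family-prop}, it is enough to check that their generic fibers are derived equivalent over $\C(B)$. (For general closed fibers, results of this kind go back to Toda \cite{To}.)

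The derived category of the generic fiber of $f$ is the Verdier quotient of $\DD(X)$ by the subcategory of objects whose support does not dominate $B$. These are exactly the objects supported on the zero locus of some nonzero homogeneous element $s$ of the section ring. By \eqref{support-eq}, $\Phi$ identifies this subcategory with the similar subcategory of $\DD(Y)$, so it induces an equivalence of the quotients.

Every element of $\C(B)$ is a ratio $s_1/s_2$ of sections of some $\omega_X^m$. It acts on an object $G$ of the quotient as the composition of $s_1:G\to G\otimes\omega_X^m$ with the inverse of $s_2$. By \eqref{section-eq}, $\Phi$ sends this endomorphism to the action of $s_1'/s_2'$ on $\Phi(G)$. Hence the equivalence of the quotients is $\C(B)$-linear, as required.
\end{proof}

\end{document}
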